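\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\FF}{\mathbf F}
\newcommand{\KK}{\mathbf K}
\newcommand{\KKbar}{\overline{\KK}}
\newcommand{\TT}{\mathbf T}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathfrak M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\GL}{\on{GL}}
\newcommand{\GSp}{\on{GSp}}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\GO}{\on{GO}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\End}{\on{End}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\ad}{\on{ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rhobar}{{\overline{\rho}}}

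\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Lifts without Auxiliary Ramification]{A Criterion for Lifting Odd Irreducible Galois Representations without Auxiliary Ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $G$ a possibly disconnected reductive group, such as $\GSp_m$ or $\GO_m$. We determine when an odd irreducible $G$-valued mod $p$ Galois representation of a totally real field has a geometric lift that lies on prescribed regular components of the local deformation rings and ramifies at no auxiliary place. Such a lift exists if the Tate dual of the adjoint representation has no invariants, or if one place away from $p$ is left unconstrained. In the remaining cases we give a necessary and sufficient condition modulo a power of the uniformizer. Nothing is assumed about the size of $p$ or of the image.
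\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Serre's conjecture implies that an odd irreducible representation $\rhobar : \Gal(\overline{\QQ}/\QQ) \to \GL_2(\overline{\FF}_p)$ has a geometric lift which ramifies only at $p$ and where $\rhobar$ does. The Galois-theoretic method of Ramakrishna \cite{ram} gives geometric lifts at the price of extra ramification. Booher \cite[Theorem 1.1]{booher} extended that method to $\GSp_m$ and $\GO_m$. He assumes that the image contains the derived group, that $p>\max(17,2(m-1))$ is unramified in the base field, and that $\rhobar$ is Fontaine-Laffaille with distinct weights. We remove the extra ramification. We also allow any reductive group, any odd prime, any irreducible image, and any regular potentially semistable condition above $p$.

Throughout, $p$ is odd, and $\O$ is the ring of integers of a finite extension of $\QQ_p$, with uniformizer $\varpi$ and residue field $k$. Let $G$ be a smooth affine $\O$-group with $G^\circ$ split reductive and $G/G^\circ$ finite. Let $G'$ be the derived group of $G^\circ$, let $\mu : G \to G/G'$ be the quotient map, and let $B \subset G^\circ$ be a Borel subgroup. Let $K$ be a totally real field, $S$ a finite set of finite places containing those above $p$, and $\Gamma_S$ the Galois group of the maximal extension unramified outside $S$ and $\infty$. For a $G$-valued representation $\rho$ over a finite ring, $\ad^0(\rho)$ denotes the adjoint action on $\on{Lie} G'$, and $\ad^0(\rho)^*$ its Tate dual.

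A continuous $\rhobar : \Gamma_S \to G(k)$ is \emph{odd} if each complex conjugation fixes a subspace of $\ad^0(\rhobar)$ of dimension $\dim G^\circ/B$. It is \emph{irreducible} if its image normalizes no proper parabolic subgroup of $G^\circ_{\overline{k}}$. Fix a lift $\nu : \Gamma_S \to (G/G')(\O)$ of $\mu \circ \rhobar$. All lifts of $\rhobar$, local or global, are required to have image $\nu$ under $\mu$. A \emph{component} at $v \nmid p$ is an irreducible component of the generic fiber of the lifting ring of $\rhobar|_{\Gamma_v}$. At $v \mid p$ we use instead a potentially semistable lifting ring, of any inertial type and any regular Hodge type.

Choose a subset $T \subset S$ containing the places above $p$, and a component $C_v$ for each $v \in T$. A \emph{prescribed lift} is a lift $\rho : \Gamma_S \to G(\O')$, for some finite extension $\O'$ of $\O$, with $\rho|_{\Gamma_v}$ on $C_v$ for all $v \in T$. Such a lift is geometric and unramified outside $S$.

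\begin{thm} \label{thm:main}
Let $p$ be odd, and let $\rhobar : \Gamma_S \to G(k)$ be odd and irreducible.
\begin{enumerate}
\item If $T \neq S$, or if $H^0(\Gamma_S, \ad^0(\rhobar)^*)=0$, then a prescribed lift exists.
\item Suppose $T=S$. A prescribed lift exists if and only if, after a finite extension of $\O$, there are an integer $n \geq 1$ and a lift $\rho_n : \Gamma_S \to G(\O/\varpi^n)$ such that $\rho_n|_{\Gamma_v}$ is the reduction of an $\O$-valued lift on $C_v$ for each $v \in S$, and
\[
\on{length}_\O H^0(\Gamma_S, \ad^0(\rho_n)^*) < n.
\]
\item There are finitely many prescribed lifts up to $G^\circ(\overline{\QQ}_p)$-conjugacy.
\end{enumerate}
\end{thm}

In particular, suppose that $S$ contains a place not above $p$. Then $\rhobar$ has a regular geometric lift unramified outside $S$ as soon as it has regular de Rham lifts at the places above $p$. In the setting of \cite{booher} we obtain the following.

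\begin{cor} \label{cor:fl}
Let $G=\GSp_m$ or $\GO_m$ with $m \geq 2$, and let $p$ be unramified in $K$. Suppose that $\rhobar : \Gamma_S \to G(k)$ is odd and irreducible. Above $p$, suppose that $\nu$ is Fontaine-Laffaille and that $\rhobar$ is Fontaine-Laffaille with distinct weights in an interval of length $\frac{p-2}{2}$, as in \cite[Theorem 1.1]{booher}. Then $\rhobar$ has a lift that is unramified outside $S$ and crystalline with those weights.
\end{cor}

\begin{remark}
Already for $\GL_2$ one cannot drop oddness or regularity, and an example of Serre with $p=3$ shows that the condition in (2) can fail; see \cite[\S1]{egpz}. For the failure in the reducible case, see \cite[\S1]{fkp2}. We do not treat $p=2$. When $S$ consists only of places above $p$ and $H^0(\Gamma_S,\ad^0(\rhobar)^*) \neq 0$, we do not decide whether some choice of components always satisfies (2). We make no claim about the Zariski closure of the image of a lift.
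\end{remark}

\subsection{Geometric Lifts and Auxiliary Ramification}

Ramakrishna's method was extended to general groups by Patrikis \cite{patrikis}. Fakhruddin, Khare and Patrikis \cite{fkp1} then treated all odd $\rhobar$ that lift locally and remain irreducible over $K(\zeta_p)$, for $p$ large in terms of $G$ and $K$. See \cite{fkp2,np} for later developments, and \cite{eg,lin,boohermr} for the existence of local lifts. All of these global results enlarge $S$. It is conjectured in \cite[\S1.1]{fkp2} that this is unnecessary for irreducible $\rhobar$.

Khare and Wintenberger \cite{kw} avoid auxiliary places by showing that a global deformation ring has positive dimension and is finite over $\O$. For classical groups this works when the image is adequate and the components are potentially diagonalizable \cite{blggt,bg}. The work closest to ours is that of Emerton, Gee, Pan and Zhu \cite{egpz}, who allow arbitrary components for $\GL_2$ under the Taylor-Wiles hypothesis (and also treat $p=2$). They observe that \cite{bll} should extend their argument to dimension three. They also ask for a version for other groups, and for one in which the Taylor-Wiles hypothesis is replaced by a precise cohomological condition. Theorem~\ref{thm:main} supplies both for odd $p$.

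\subsection{Overview of the Proof}

We follow the strategy of \cite{kw}, and both halves need new input. When $\ad^0(\rhobar)^*$ has invariants, the usual presentation of the global ring has too many relations. In \S\ref{sec:deformations} we show that the invariants also give syzygies among the relations. The condition in Theorem~\ref{thm:main}(2) lets these syzygies restore the lost dimension.

Finiteness reduces to Theorem~\ref{thm:rigid}, which rules out non-constant families over $k[[t]]$ that are of bounded Hodge type above $p$. In characteristic $p$ one may change the Hodge type, an idea of Allen and Calegari \cite{ac} also used in \cite{egpz}. So we may pass to a self-dual linear representation without worrying about repeated weights. In \S\ref{sec:local} we show that any such local family lies, potentially, on a crystalline component containing a sum of characters.

The self-dual representation is usually residually reducible. In \S\ref{sec:congruence} we therefore prove a lifting statement that starts from a congruence to an automorphic representation modulo $t^{10a}$, where $a$ does not depend on the base field. It draws on the relative deformation theory of \cite{fkp1} and on the Taylor-Wiles arguments with bounded denominators of \cite{nt1,thorne}. In dimension two, congruences modulo a large power of a uniformizer are used in \cite{thorne2,dt}. In \S\ref{sec:dwork} we produce the congruence, using the Dwork family with ramified coefficients and the tensor product trick of Harris in the form found in \cite{blggt}.

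We write $\chi$ for the $p$-adic cyclotomic character, which has Hodge-Tate weight $-1$. We put $\Lambda = k[[t]]$ and $\KK = k((t))$.

\section{Deformations of Galois Representations} \label{sec:deformations}

\subsection{Lifting Rings}

For $v \in T$, let $R_v$ be the reduced $\O$-flat quotient of the local lifting ring defined by $C_v$.

\begin{fact}[{\cite[Theorem A and \S3.4]{bg}; see also \cite[\S4]{fkp1}}]
The quotient $R_v$ is stable under conjugation by the formal completion $\widehat{G}'$ of $G'$ at the identity. Its dimension is $1 + \dim G'$ if $v \nmid p$, and $1+\dim G' + [K_v:\QQ_p]\dim G^\circ/B$ if $v \mid p$.
\end{fact}

Let $R^\loc$ be the completed tensor product of the $R_v$; it is equidimensional. Let $R^\square$ represent the lifts $\rho$ of $\rhobar$ whose restriction at each $v \in T$ factors through $R_v$. Let $R$ represent such lifts together with points $(g_v)_{v \in T}$ of $\widehat{G}'$. Then $R$ is a power series ring over $R^\square$ in $\#T \cdot \dim G'$ variables, and the lifts $g_v^{-1} \rho|_{\Gamma_v} g_v$ make it an $R^\loc$-algebra.

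\subsection{The Lower Bound}

\begin{prop} \label{prop:lower}
If $T \neq S$, or if $\rho_n$ as in Theorem~\ref{thm:main}(2) exists, then $\dim R^\square \geq 1 + \dim G'$.
\end{prop}

\begin{proof}
Let $\rho$ be the universal lift. For a finitely generated $R$-module $W$, let $H^i_T(W)$ be the cohomology of the mapping fiber of
\[
C^{\geq 1}(\Gamma_S, \ad^0(\rho) \otimes_R W) \to \bigoplus_{v \in T} C^\bullet(\Gamma_v, \ad^0(\rho) \otimes_R W),
\]
where the source is the complex of continuous cochains with its degree zero term deleted. As usual, $H^1_T(W)$ is the module of $R^\loc$-derivations $R \to W$. The obstruction to splitting a square-zero extension of $R^\loc$-algebras with kernel $W$ lies in $H^2_T(W)$. By Poitou-Tate duality, for $W$ of finite length $H^3_T(W)$ vanishes if $T \neq S$, and is dual to $H^0(\Gamma_S,(\ad^0(\rho)\otimes W)^*)$ if $T=S$.

Put $h_i = \dim_k H^i_T(k)$. These Galois groups have $p$-cohomological dimension two, so their cochain complexes are perfect \cite[\S4.2]{nekovar}. Hence there is a complex
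\[
R^{h_1} \longrightarrow R^{h_2} \overset{\Xi}{\longrightarrow} R^{h_3}
\]
which computes $H^\bullet_T(W)$ after tensoring with $W$. The Euler characteristic formulas and oddness give
\[
h_1 - h_2 + h_3 = \dim G' - [K:\QQ] \dim G^\circ/B.
\]
Write $R = A/J$ with $A = R^\loc[[x_1,\ldots,x_{h_1}]]$. Then $\dim A - (h_2-h_3) = 1 + (\#T+1)\dim G'$, so we must show that $\dim A/J \geq \dim A - (h_2-h_3)$.

Represent the obstruction to splitting $A/J^2 \to R$ by a vector $f$ with $h_2$ entries in $J$. These entries generate $J$. Indeed, a non-zero functional on $J/\m_A J$ killing them would give a quotient of $A$ isomorphic to $R \oplus k \epsilon$, which needs $h_1+1$ generators over $R^\loc$. If $h_3=0$, Krull's theorem finishes the proof.

Otherwise, lift $\Xi$ to $A$. As $f$ is a cocycle, $\Xi f$ has entries in $J^2$. After changing $\Xi$ by a matrix with entries in $J$, we may therefore assume $\Xi f=0$. The lift $\rho_n$ and its local lifts define $y : A \to \O$ with $y(J) \subset \varpi^n \O$. The cokernel of $y(\Xi)$ modulo $\varpi^n$ is $H^3_T(\O/\varpi^n)$, which has length less than $n$. So some $h_3 \times h_3$ minor $\delta$ of $\Xi$ has $y(\delta) \notin \varpi^n\O$. By Cramer's rule $\delta J \subset J_0$, where $J_0$ is generated by the $h_2-h_3$ entries of $f$ complementary to this minor.

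Replace $A$ by its quotient by a minimal prime contained in $\ker y$. It is a complete local domain of the same dimension. By a theorem of McAdam \cite[Theorem 5.4.6]{hs}, each associated prime of the integral closure $\overline{J_0}$ has height at most the number of generators of $J_0$. If $J$ had height greater than $h_2-h_3$, it would lie in none of these primes, and $\delta$ would lie in $\overline{J_0}$. This would force $y(\delta) \in y(J_0)\O \subset \varpi^n \O$, a contradiction.
\end{proof}

\subsection{Bounded Representations and the Upper Bound}

\begin{defn}
Let $L$ be a finite extension of $\QQ_p$. A profinite $\ZZ_p[\Gamma_L]$-module is \emph{$h$-semistable} if each of its finite quotients is a subquotient of a lattice in a semistable representation with Hodge-Tate weights in $[-h,h]$. It is \emph{bounded} if this holds for some $h$ over some finite extension of $L$. A Galois representation of a number field is \emph{bounded} if it is unramified almost everywhere and bounded at each place above $p$.
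\end{defn}

For representations over $\Lambda$, boundedness is preserved by sums, tensor products, duals, subquotients, restriction, induction, and finite extension of $\Lambda$. The universal representation over a reduced $\O$-flat quotient of a potentially semistable lifting ring is bounded. This is because each finite quotient of such a ring is a quotient of its image in a finite product of rings of integers.

\begin{fact} \label{fact:bounded}
\begin{enumerate}
\item On a bounded module killed by $p$, some ramification subgroup of $\Gamma_L$ in the upper numbering acts trivially \cite[Theorem 1.1]{cl}.
\item A $p$-adic representation containing an $h$-semistable lattice is semistable \cite{liu}.
\end{enumerate}
\end{fact}

Sections \ref{sec:local}--\ref{sec:dwork} prove the following theorem.

\begin{thm} \label{thm:rigid}
Let $x$ be a bounded Galois representation of a number field, with values in $\GL_m(\Lambda)$. Then the Zariski closure of its image over $\KKbar$ has unipotent identity component.
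\end{thm}

\begin{prop} \label{prop:upper}
If $\rhobar$ is irreducible, then $\dim R^\square/\varpi \leq \dim G'$.
\end{prop}

\begin{proof}
Let $\mathfrak p$ be a prime of $R^\square/\varpi$ of dimension one. Normalizing gives a lift $x$ over some $k'[[t]]$, which is bounded in a faithful representation of $G$. Since the scheme of parabolic subgroups is proper, the generic fiber of $x$ is irreducible. By the Borel-Tits theorem, the normalizer of a non-trivial connected unipotent subgroup normalizes a proper parabolic. So Theorem~\ref{thm:rigid} shows that $x$ has finite image.

Put $G^{\ad} = G/Z(G^\circ)$. The homomorphisms from a given finite group to $G^{\ad}$ form only finitely many closed $G^\circ$-orbits, which are therefore defined over $\overline{k}$, and irreducible homomorphisms have closed orbits \cite{martin}. The orbit containing the generic point of $x$ thus contains its special point $\rhobar$.

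Evaluate the universal lift on topological generators $\gamma_1,\ldots,\gamma_h$ of its image. We have shown that the resulting map $\on{Spec} R^\square/\varpi \to (G^{\ad})^h$ sends every such $\mathfrak p$, and hence every point, into the orbit of $\rhobar$. As $G \to G^{\ad} \times G/G'$ is finite, $(R^\square/\varpi)_{\mathrm{red}}$ is finite over a completed local ring of this orbit. The orbit has dimension at most $\dim G'$.
\end{proof}

\subsection{Producing the Lifts}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under the hypotheses of Proposition~\ref{prop:lower}, the two bounds give $R^\square[1/p] \neq 0$, and any closed point is a prescribed lift. This proves sufficiency in (2). It also proves (1), where for $T=S$ we take $n=1$.

Conversely, let $\rho$ be a prescribed lift. Its generic fiber is irreducible. By the Killing form, an invariant of the Tate dual of its adjoint representation is an element $Y$ with $\on{Ad}\rho(g) Y = \chi(g)^{-1} Y$ for all $g$. Such a $Y$ is nilpotent, and $\rho$ normalizes its Jacobson-Morozov parabolic, so $Y=0$. Hence $H^0(\Gamma_S,\ad^0(\rho \bmod \varpi^n)^*)$ has bounded length, and the condition in (2) holds for large $n$.

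Finally, $\dim R^\square[1/p] \leq \dim G'$, while each prescribed lift has a closed orbit of dimension $\dim G'$. So each irreducible component of $\on{Spec} R^\square[1/p]$ lies in one orbit. This gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fl}]
Take $T$ to be the set of places above $p$. Crystalline local lifts with the given weights exist by \cite[\S5]{booher}. Via the trace form, an element of $H^0(\Gamma_S,\ad^0(\rhobar)^*)$ is a matrix $Y \in \on{Lie} G'_k$ with $\on{Ad}\rhobar(g) Y = \chi(g)^{-1}Y$. Its set of eigenvalues is stable under $\FF_p^\times$. The hypothesis on the weights forces $p \geq 2m$, so $Y$ is nilpotent. If $Y \neq 0$, the image of its last non-zero power is a stable isotropic subspace, contradicting irreducibility. So Theorem~\ref{thm:main}(1) applies.
\end{proof}

\section{Bounded Representations of Local Fields} \label{sec:local}

From now on the letters $B$, $S$, $T$, $R$ and $n$ are free for other uses. Let $L$ be a finite extension of $\QQ_p$. Let $R^{\mathrm{cr}}_N$ be the ring of crystalline lifts of the trivial $N$-dimensional representation with all labeled weights $\{0,\ldots,N-1\}$. Its generic fiber is regular \cite{kisin2}, so a point of characteristic zero lies on a unique irreducible component. The components are stable under conjugation by $\GL_N$. The same holds for the semistable lifting rings of the trivial representation, and for its $\O$-flat lifting rings away from $p$ \cite[Lemma 1.2.2]{blggt}.

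\begin{prop} \label{prop:local}
Let $N \geq 2$, and let $r : \Gamma_L \to \GL_N(\Lambda)$ be bounded. After finite extensions of $L$ and $\O$, the representation $r$ is trivial modulo $t$ and lies on an irreducible component of $\on{Spec} R^{\mathrm{cr}}_N$ that contains a direct sum of characters.
\end{prop}

The conclusion persists under further extension of $L$. We will put $r$ in a normal family whose general member is ordinary, and identify the component using a symmetric power.

\subsection{A Family of Kisin Modules}

Assume that $r$ is $h$-semistable and trivial modulo $t$, that $\zeta_p \in L$, and that $k$ contains the residue field $k_L$. Fix a uniformizer $\pi_L$ and put $L_\infty = L(\pi_L^{1/p^\infty})$. A free \'etale $\varphi$-module over a $k$-algebra $B$ is given by matrices $A_\iota \in \GL_N(B[[u]][1/u])$, indexed by the embeddings $\iota : k_L \to k$.

\begin{lem} \label{lem:matrices}
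The \'etale $\varphi$-module of $r|_{\Gamma_{L_\infty}}$ is the $t$-adic completion of one given by matrices $A_\iota \in \GL_N(\Lambda[[u]][1/u])$ with $A_\iota \equiv 1 \bmod t$.
\end{lem}

\begin{proof}
Let $M_i$ be the \'etale $\varphi$-module of $r \bmod t^i$. Tate twists are trivial modulo $p$, so by \cite{kisin1} it contains a lattice of height at most $2h$. There are finitely many such lattices, and the height condition passes to sums, images, and intersections with \'etale submodules \cite[\S2]{liu}. So we may choose $t$-stable lattices $\M_i \subset M_i$ of height at most $2h$ with surjective transition maps.

The lattices $t^{-i}\ker(\M_{i+1} \to \M_i) \subset M_1$ increase with $i$ and have height at most $2h$, so they stabilize. Therefore $\M = \varprojlim \M_i$ is finite over $k[[t,u]]$, and $\M[1/u]/t = M_1$. The module $\M[1/u]$ is \'etale and torsion-free, hence free over the principal ideal domain $k[[t,u]][1/u]$. Take a basis lifting a $\varphi$-invariant basis of $M_1$.
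\end{proof}

Let $m$ be a positive multiple of $p-1$, and put $\lambda = m(1-N,3-N,\ldots,N-1)$. Let $\Z_N$ be the stack over $k$ of lattices in \'etale $\varphi$-modules for which each $A_\iota$ lies in the Schubert variety of $u^\lambda$ in the affine Grassmannian. It is irreducible, of finite type, and smoothly equivalent to a product of Schubert varieties \cite{pr2}. Hence it is normal \cite{pr1}. Let $z_0$ be the point with all $A_\iota=1$. For $m$ large, Lemma~\ref{lem:matrices} gives a $\Lambda$-point of $\Z_N$ centered at $z_0$. With the same $m$, there is a map $\Sym^{N-1} : \Z_2 \to \Z_N$ preserving base points.

After scaling by a power of $u$, these lattices are Kisin modules of bounded height. Put $L' = L(\pi_L^{1/p^j})$ with $j$ large. The action of $\Gamma_{L_\infty}$ then extends canonically to $\Gamma_{L'}$, and this gives a morphism from $\Z_N$ to the Emerton-Gee stack of $L'$ \cite[\S4.5]{eg}, following \cite{cl}. The extension is the unique one that commutes with $\varphi$ and moves the lattice only by a multiple of a fixed large power of $u$. For $j$ large it is therefore compatible with $\Sym^{N-1}$ and with $\varphi$-stable flags, and it is unramified on the rank one pieces in the next lemma.

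\begin{lem} \label{lem:ordinary}
Over a dense open substack $\Z_N^\circ$, the lattice has a canonical $\varphi$-stable full flag whose graded pieces give pairwise distinct unramified characters. The map $\Sym^{N-1}$ carries a dense open substack of $\Z_2^\circ$ into $\Z_N^\circ$, compatibly with the flags.
\end{lem}

\begin{proof}
Over the open Schubert cell we can locally choose bases with $A_\iota = u^\lambda g_\iota$ and $g_\iota \in \GL_N(B[[u]])$. Impose the open condition that the leading principal minors of each $g_\iota(0)$ be units. Drop $\iota$ from the notation, write $\lambda = (\lambda_1,\lambda')$, and write $g$ in blocks of sizes $1$ and $N-1$. The line spanned by the column $(1,w)$ is $\varphi$-stable when
\[
w = u^{\lambda'-\lambda_1} (g_{21} + g_{22}\varphi(w))(g_{11}+g_{12}\varphi(w))^{-1}.
\]
The right side is a contraction of $uB[[u]]^{N-1}$, so there is a unique solution there. The quotient has a matrix $u^{\lambda'}g'$, where $g'(0)$ is the Schur complement of $g_{11}(0)$ in $g(0)$. Induction gives the flag.

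On the $i$th graded piece, $\varphi$ is $u^{\lambda_i}$ times a unit whose constant term is a ratio of consecutive minors. As $p-1$ divides $\lambda_i$, this piece gives an unramified character. These characters are generically distinct. The last claim holds because $\Sym^{N-1}$ preserves the big Bruhat cell.
\end{proof}

\subsection{Identifying the Component}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\X_N$ be the crystalline substack of weights $\{0,\ldots,N-1\}$ in the Emerton-Gee stack of $L'$. It is a flat $p$-adic formal algebraic stack of finite type, with versal ring $R^{\mathrm{cr}}_N$ at the trivial representation \cite[\S4.8]{eg}. Its smooth charts are excellent with regular generic fiber. So it has a finite normalization $\widetilde{\X}_N$, and a map to $\X_N$ from a normal flat formal stack of finite type lifts uniquely to $\widetilde{\X}_N$. The points of $\widetilde{\X}_N$ above the trivial representation correspond to the irreducible components of $\on{Spec} R^{\mathrm{cr}}_N$.

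Let $\Y_N$ be the $p$-adic formal stack of $(\varphi,\Gamma)$-modules with a full flag whose $i$th graded piece, counted from the bottom, is $\mathrm{ur}_{a_i}\chi^{1-i}$, with all $a_i-a_j$ units for $i \neq j$. The ratios of these characters have vanishing $H^0$ and $H^2$. Since the Herr complex is perfect \cite[\S5.1]{eg}, $\Y_N$ is the quotient by a torus of a tower of vector bundles over an open subset of a torus. In particular it is smooth over $\O$. Its points over finite flat $\O$-algebras are ordinary, hence semistable, and are crystalline as the $a_i$ are distinct. So $\Y_N$ maps to $\X_N$, and hence to $\widetilde{\X}_N$.

By Lemma~\ref{lem:ordinary}, $\Z_N^\circ$ maps to $\Y_N$. As $\Z_N$ is reduced, all of it maps to $\X_N$. As $\Z_N$ is normal, the map $\Z_N^\circ \to \widetilde{\X}_N$ extends uniquely to $\Z_N$. The image of $z_0$ selects a component $C_N$, and every family in $\Z_N$ over a complete local ring centered at $z_0$ lies on $C_N$.

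The map $\Sym^{N-1}$ lifts to $\widetilde{\X}_2 \to \widetilde{\X}_N$. The two resulting maps $\Z_2 \to \widetilde{\X}_N$ agree on a dense open substack, where both factor through $\Y_2$, so they agree everywhere. Thus $C_N$ contains $\Sym^{N-1} C_2$. Two-dimensional Barsotti-Tate representations are potentially diagonalizable \cite[Lemma 4.4.1]{gk}. So after a finite extension $C_N$ maps into a component containing a sum of characters.

Finally, our $\Lambda$-point of $\Z_N$ gives a representation $r'$ on $C_N$ which, after conjugation, agrees with $r$ on $\Gamma_{L_\infty}$. Both are bounded, so both are trivial on some ramification subgroup. As $L_\infty/L$ is arithmetically profinite, this subgroup and $\Gamma_{L_\infty}$ generate an open subgroup. On it, $r=r'$.
\end{proof}

\section{Consequences of a Deep Congruence} \label{sec:congruence}

Let $F$ be an imaginary CM field with totally real subfield $F^+$, and assume $\zeta_p \notin F$. Put $F_\infty = F(\zeta_{p^\infty})$, and fix a complex conjugation $c$. For even $n$, call $\rho : \Gamma_F \to \GL_n(B)$ \emph{polarized} if
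\[
\rho(cgc) = \chi(g)^{1-n} J \, {}^t\rho(g)^{-1} J^{-1}
\]
for a symmetric $J \in \GL_n(B)$. The choice of $J$ extends $\rho$ to a homomorphism $\Gamma_{F^+} \to \mathcal G_n(B)$ with multiplier $\chi^{1-n}$ \cite[\S2.1]{cht}. We call a $p$-adic representation \emph{automorphic} if it comes from a regular algebraic, conjugate self-dual, cuspidal representation.

Fix a polarized $\rho : \Gamma_F \to \GL_n(\Lambda)$ that is unramified almost everywhere. Put $\Delta = \rho(\Gamma_{F_\infty})$. Let $\g = M_n(\Lambda)$, with the adjoint action of $\Gamma_{F^+}$, and let $\g_b = \g/t^b$. A CM extension $F'/F$ is \emph{admissible} if $\zeta_p \notin F'$ and $\rho(\Gamma_{F'_\infty}) = \Delta$. The image of $\rho \oplus \chi$ has open Frattini subgroup, so every CM extension linearly disjoint from a certain finite extension is admissible.

\subsection{Ample Representations}

A \emph{simple projector} of a matrix is the spectral projector for a simple root of its characteristic polynomial.

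\begin{defn} \label{def:ample}
We say $\rho$ is \emph{ample} if $\Delta$ is topologically finitely generated and:
\begin{enumerate}[(i)]
\item the simple projectors of the elements of $\Delta$ span $M_n(\KKbar)$;
\item a cocycle $\psi : \Delta \to M_n(\KKbar)$ is a coboundary if $\tr(\psi(\gamma)e)=0$ for all $\gamma \in \Delta$ and all simple projectors $e$ of $\gamma$.
\end{enumerate}
\end{defn}

For a matrix $\gamma$ with characteristic polynomial $P_\gamma(X) = (X-\alpha)P^\flat(X)$, put $\Pi(\gamma,\alpha) = P^\flat(\gamma)$. If $\alpha$ is a simple root, this is $P'_\gamma(\alpha)$ times the corresponding projector.

\begin{lem} \label{lem:constant}
Suppose $\rho$ is ample. After a finite extension of $\Lambda$, there are an integer $a \geq 1$ and a finite set $\Sigma$ of pairs $(\gamma,\alpha)$, with $\gamma \in \Delta$ and $\alpha \in \Lambda$ a simple eigenvalue of $\gamma$, such that:
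\begin{enumerate}
\item each $P'_\gamma(\alpha)$ divides $t^a$, and the $\Lambda$-span of $\Delta$ contains $t^a\g$;
\item for every $b$, a class $\psi \in H^1(\Gamma_{F^+},\g_b(1))$ is killed by $t^a$ if $\tr(\psi(g)\Pi(\rho(g),\alpha))=0$ whenever $g \in \Gamma_{F_\infty}$ and $(\rho(g),\alpha) \in \Sigma$.
\end{enumerate}
The same $a$ and $\Sigma$ work after any admissible extension of $F$ and any extension of $k$.
\end{lem}

\begin{proof}
The continuous cocycles $\Delta \to \g$ form a finite $\Lambda$-module. Choose $\Sigma$ so that its projectors already span, and already cut out the coboundaries in this module tensored with $\KKbar$. Extend $\Lambda$ to contain the eigenvalues. Choose $a_1$ so that the $\Pi(\gamma,\alpha)$ span a module containing $t^{a_1}\g$. Then $t^{a_1}$ carries every $\Delta$-invariant element of $\g \otimes \KK/\Lambda$ to a scalar.

Consider the continuous cocycles $\Delta \to \g \otimes \KK/\Lambda$ satisfying the conditions indexed by $\Sigma$. They form a cofinitely generated $\Lambda$-module. By the choice of $\Sigma$, its divisible part consists of coboundaries. So some $t^{a_2}$ carries the whole module into the coboundaries.

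Let $\psi$ be as in (2), and restrict it to $\Gamma_{F_\infty}$. For $g' \in \ker \rho$ we have $\psi(g'g)=\psi(g')+\psi(g)$, so $\psi(g')$ is orthogonal to every $\Pi(\gamma,\alpha)$. Thus $t^{a_1}\psi$ factors through $\Delta$, and $t^{a_1+a_2}\psi$ is the coboundary of some $X \in \g \otimes \KK/\Lambda$. Here $t^bX$ is invariant, so after subtracting a scalar $t^{a_1}X$ lies in $\g_b$. Hence $t^{2a_1+a_2}\psi$ is inflated from $\Gal(F_\infty/F^+)$, and $t^{3a_1+a_2}\psi$ comes from the cohomology of this group with scalar coefficients. That cohomology vanishes, because the group is abelian and acts on the twisted scalars by a non-trivial character. Take $a \geq 3a_1+a_2$ large enough for (1).
\end{proof}

Let $\rho' : \Gamma_F \to \GL_n(\O)$ have the same residual representation as $\rho$. We say $\rho$ and $\rho'$ are \emph{linked} at a place $w$ if, after finite extensions of $F_w$ and $\O$, both are specializations of one representation over a complete local Noetherian $\O$-flat domain with residue field $k$. If $w \mid p$, we require this representation to be bounded.

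\begin{prop} \label{prop:congruence}
Let $\rho$ be ample, with $a$ as in Lemma~\ref{lem:constant}, and let $\rho' : \Gamma_F \to \GL_n(\O)$ be automorphic. Let $\tau \in \varpi\O$ satisfy $p \in \tau^{10a}\O$. Suppose that $\rho' \bmod \tau^{10a}$ is the image of $\rho$ under the $k$-algebra map $\Lambda \to \O/\tau^{10a}$ sending $t$ to $\tau$. Suppose also that above each finite place of $F^+$ there is a place where $\rho$ and $\rho'$ are linked. Then $\tr \rho$ takes values in $k$.
\end{prop}

The rest of this section proves the proposition.

\subsection{A Connecting Family}

By Nakayama's lemma, the span of $\rho'(\Gamma_{F_\infty})$ contains $\tau^a M_n(\O)$. In particular $\rho'|_{\Gamma_{F_\infty}}$ is absolutely irreducible. Let $J'$ be a primitive matrix realizing the conjugate self-duality of $\rho'$. Then $J'J^{-1}$ is scalar modulo $\tau^{9a}$, so we may scale $J'$ to be congruent to $J$. It is symmetric or alternating, and hence symmetric. We now view $\rho$ and $\rho'$ as $\mathcal G_n$-valued homomorphisms, congruent modulo $\tau^{9a}$.

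After an admissible solvable base change, we may assume the following. The extension $F/F^+$ is unramified at all finite places, and $[F^+:\QQ]$ is even. There is a finite set $S$ of places of $F^+$, split in $F$, outside which $\rho$ and $\rho'$ are unramified. It contains the places above $p$ and at least one other. The links are defined over $\Gamma_v$ for $v \in S$, and are $h$-semistable above $p$. The automorphic representation $\pi$ giving $\rho'$ has Iwahori-fixed vectors above $p$. Here and below we identify a split place with a chosen place of $F$ above it.

After enlarging $\O$, we may take the rings of the links to be geometrically irreducible. Their completed tensor product then has irreducible spectrum \cite[Lemma 3.3]{blght}. We obtain a complete local domain $A$, representations $\rho_v : \Gamma_v \to \GL_n(A)$ for $v \in S$, and maps $x : A \to \Lambda$ and $x' : A \to \O$ carrying $\rho_v$ to $\rho|_{\Gamma_v}$ and $\rho'|_{\Gamma_v}$. The ideal
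\[
\mathfrak q = x^{-1}(t^{9a}\Lambda) \cap x'^{-1}(\tau^{9a}\O)
\]
is open and contains $p$. After a second admissible solvable base change, keeping the same $A$, every $\rho_v$ is trivial modulo $\mathfrak q$.

Let $D$ be the completion of the graded ring $A[t,t^{-8a}\mathfrak q] \subset A[t^{\pm 1}]$ at its graded maximal ideal. The maps $x$ and $x'$ extend to $D$, with $x(t)=t$ and $x'(t)=\tau$.

\begin{lem} \label{lem:domain}
The ring $D$ is a domain.
\end{lem}

\begin{proof}
The normalization of the graded ring is graded. Its degree zero part is the normalization of $A$, which is local. So it has only one graded maximal ideal, and all primes above the given maximal ideal are graded. The local ring we completed is therefore excellent and unibranch.
\end{proof}

Let $I = \ker x \cap \ker x'$ and $D_i = D/t^iI$. We have $D/I = \Lambda \times_k \O$, which has no $t$-torsion, so $t^iI = I \cap t^iD$. Since $p \in t^{8a}D$, we may view $\rho$ as a homomorphism to $\mathcal G_n(D/t^{8a})$. It agrees modulo $I$ with the pair $(\rho,\rho')$. The two glue to a homomorphism
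\begin{equation} \label{eq:start}
\Gamma_{F^+,S} \to \mathcal G_n(D_{8a})
\end{equation}
whose restriction at each $v \in S$ is $\rho_v$.

Put $b=2a+1$. For each $\psi$ in the finite group $H^1(\Gamma_{F^+,S},\g_b(1))$ with $t^a\psi \neq 0$, choose a pair $(g_\psi,\alpha_\psi)$ violating the condition in Lemma~\ref{lem:constant}(2). For each large $j$, use the Chebotarev density theorem to choose a set $Q_j$ of split places outside $S$, one for each such $\psi$. We choose them so that Frobenius lifts $\phi_v$ converge to $g_\psi$ in $\Gamma_{F,S}$ as $j \to \infty$, and so that the norms satisfy $q_v \equiv 1 \bmod p^{j+b}$. Let $\sigma_v$ generate tame inertia at $v$, and put $\Pi_v = \Pi(\rho(g_\psi),\alpha_\psi)$.

Suppose $\phi \in M_n(D)$ is congruent to $\rho(g_\psi)$ modulo $t^{6a}$. By Hensel's lemma it has a unique eigenvalue $u(\phi) \equiv \alpha_\psi \bmod t^{a+1}$. Put $\Pi(\phi) = \Pi(\phi,u(\phi))$. If $\phi \equiv \phi' \bmod t^i$, then $\Pi(\phi) \equiv \Pi(\phi') \bmod t^{i-a}$. Thus for $y \in t^{6a}I$, the image of $y\Pi(\phi)$ in $M_n(D_i)$ depends only on the image of $\phi$.

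\begin{lem} \label{lem:family}
For all large $j$ there is $\rho_j : \Gamma_{F^+,S \cup Q_j} \to \mathcal G_n(D_j)$, with multiplier $\chi^{1-n}$, such that:
\begin{enumerate}
\item $x \circ \rho_j = \rho$, $x' \circ \rho_j = \rho'$, and $\rho_j \equiv \rho \bmod t^{6a}$;
\item for $v \in S$, the restriction $\rho_j|_{\Gamma_v}$ is conjugate to $\rho_v$;
\item for $v \in Q_j$, it is tame and $\rho_j(\sigma_v) = 1 + y_v \Pi(\rho_j(\phi_v))$ with $y_v \in t^{6a}I$.
\end{enumerate}
\end{lem}

\begin{proof}
Define a Selmer condition for $\g_b$ as follows. For $v \in S$ put $\mathcal L_v=0$. For $v \in Q_j$ let $\mathcal L_v$ consist of the classes $\xi$ with $\xi(\sigma_v) \in \Lambda \Pi_v$. A class orthogonal to the latter is unramified and satisfies $\tr(\psi(\phi_v)\Pi_v)=0$. So by our choice of $Q_j$, the dual Selmer group is killed by $t^a$. By Poitou-Tate duality, $t^a$ kills both the locally trivial classes in $H^2(\Gamma_{F^+,S\cup Q_j},\g_b)$ and the cokernel of
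\[
H^1(\Gamma_{F^+,S \cup Q_j},\g_b) \to \bigoplus_{v \in S \cup Q_j} H^1(\Gamma_v,\g_b)/\mathcal L_v.
\]
The same holds for $W = \g_b \otimes_\Lambda I/t^bI$, which is a product of copies of $\g_b$ since $I$ has no $t$-torsion.

Call a homomorphism over $D_i$ satisfying (1)--(3) a \emph{solution}. The map \eqref{eq:start} is a solution for $i=8a$. Suppose given a solution over $D_i$, with $8a \leq i<j$. For $i' \geq 6a$, the extension $D_{i'+b} \to D_{i'}$ has square zero and lifting along it is controlled by $W$. Passing from $i'$ to $i'-a$ induces multiplication by $t^a$ on $W$.

The local restrictions lift to $D_{i+b}$, keeping the shapes (2) and (3). At $v \in Q_j$ we simply lift $y_v$ and the image of $\phi_v$. The resulting matrices commute, and the image of $\sigma_v$ has order dividing $q_v-1$ because $p \in tD$. So the global obstruction is locally trivial, and the reduction of our solution to $D_{i-a}$ lifts to $D_{i-a+b}$.

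This lift differs from local lifts of the right shape by classes in $H^1(\Gamma_v,W)$. Reduce to $D_{i-2a+b} = D_{i+1}$, which multiplies these classes by $t^a$. After twisting by a global cocycle with entries in $t^{i-2a}I$, they then lie in the $\mathcal L_v$. Twisting by a cocycle in $\mathcal L_v$ preserves the shape (3): it changes $y_v$ by an element of $t^{i-2a}I$, and changes $\Pi(\phi)$ by a multiple of $t^{i-3a}$, which $y_v$ kills in $D_{i+1}$. We have found a solution over $D_{i+1}$.
\end{proof}

\subsection{Hecke Algebras}

By \cite{labesse}, $\pi$ descends to a definite unitary group that is quasi-split at all finite places. We use algebraic modular forms over $\O$ of the weight of $\pi$, as in \cite[\S3.3]{cht}. Fix a level $U$ at which $\pi$ occurs. We take it hyperspecial outside $S$, Iwahori above $p$, and so small at the other places of $S$ that all stabilizers are trivial. Every automorphic representation of the unitary group has an associated Galois representation, possibly reducible, satisfying local-global compatibility at the split places \cite{labesse,caraiani}.

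For $v \in Q_j$, let $U_0(v)$ be the parahoric subgroup of type $(n-1,1)$. Its last entry maps it onto the maximal $p$-quotient $\Theta_v$ of $k(v)^\times$; let $U_1(v)$ be the kernel. Put $\Theta_j = \prod_v \Theta_v$, and let $\mathfrak a \subset \O[\Theta_j]$ be the augmentation ideal. The module $M_j$ of forms of level $U_1(Q_j)$ is free over $\O[\Theta_j]$, and $M_j/\mathfrak a$ is the module of forms of level $U_0(Q_j)$.

Let $\TT_j \subset \End(M_j)$ be generated by the unramified Hecke operators at split places and by operators $U_v$ for $v \in Q_j$. Here $U_v$ is the double coset of $\on{diag}(1,\ldots,1,\varpi_v)$, where $\varpi_v$ corresponds to $\phi_v$, scaled by a power of $q_v$ so that its eigenvalues are eigenvalues of $\phi_v$. The algebra $\TT_j$ carries a determinant of $\Gamma_F$ in the sense of \cite{chenevier}.

A local representation with a $U_1(v)$-fixed vector is a quotient of a standard module with such a vector. Computing the Jacquet module of the latter leaves three cases for its parameter.
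\begin{itemize}
\item It is unramified, and $U_v$ satisfies the characteristic polynomial of $\phi_v$.
\item It is the sum of an unramified parameter and a tamely ramified character, and $U_v$ acts by the value of this character on $\phi_v$.
\item It is the sum of an unramified parameter and a two-dimensional Steinberg block, and $U_v$ acts by one of the two eigenvalues of $\phi_v$ on this block.
\end{itemize}
The second case does not occur at level $U_0(v)$. In every case $\det \sigma_v$ gives the action of a generator of $\Theta_v$, and
\begin{equation} \label{eq:relations}
P_{\phi_v}(U_v)=0, \qquad (\phi_v-U_v)(\sigma_v-1)(\phi_v-U_v)=0.
\end{equation}
These relations also hold for $\rho_j$, with $U_v$ replaced by the image $u_v \in D_j$ of $u(\phi)$ for a lift $\phi$ of $\rho_j(\phi_v)$.

The representation $\pi$ gives a primitive eigenvector $m_0 \in M_j/\mathfrak a$ with $U_v m_0 = x'(u_v)m_0$. Localize $\TT_j$ and $M_j$ at the corresponding maximal ideal. Let $R_j \subset \TT_j \times D_j$ be the closed $\O$-subalgebra generated by the coefficients of the characteristic polynomials of elements of $\Gamma_F$ and by the pairs $(U_v,u_v)$, which we again call $U_v$. Write $\Tr_j : \Gamma_F \to R_j$ for the trace. The elements $\det \sigma_v$ make $R_j$ an $\O[\Theta_j]$-algebra. It acts on $m_0$ through the composite $x' : R_j \to D_j \to \O$.

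\begin{lem} \label{lem:cotangent}
The module $\Psi_j = \widehat{\Omega}_{R_j/\O[\Theta_j]} \otimes_{x'} \O$ has length bounded independently of $j$, for $j$ large.
\end{lem}

\begin{proof}
Let $\Gamma_j$ be the largest quotient of $\Gamma_{F,S \cup Q_j}$ in which the kernel of the residual representation is pro-$p$. Define $\Gamma_0$ in the same way, without $Q_j$. Our determinants factor through $\Gamma_j$ \cite[Lemma 3.8]{chenevier}. Fix finitely many $\gamma_i \in \Gamma_F$ that generate $\Gamma_0$. The kernel of $\Gamma_j \to \Gamma_0$ is pro-$p$ and normally generated by the $\sigma_v$, so the $\gamma_i$ and $\sigma_v$ generate $\Gamma_j$. Let $\Phi$ be the free profinite group on symbols $\gamma_i,\phi_\psi,\sigma_\psi$; it surjects onto every $\Gamma_j$. The $R_j$ are then quotients of a single Noetherian ring $R$, namely the pseudodeformation ring for $\Phi$ \cite[Proposition 3.7]{chenevier} with one variable $U_\psi$ adjoined for each $\psi$.

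The $\Psi_j$ thus have a bounded number of generators. Suppose their lengths are unbounded. Along a subsequence there are surjections $R_j/\mathfrak a \to \O[\epsilon]/(\epsilon^2,\varpi^{m_j}\epsilon)$ lifting $x'$, with $m_j \to \infty$. By compactness we may assume that they converge to a surjection $R \to \O[\epsilon]/\epsilon^2$. Modulo $\epsilon$, its determinant is that of $\rho'$, pulled back along $\phi_\psi \mapsto g_\psi$ and $\sigma_\psi \mapsto 1$. As $\rho'$ is absolutely irreducible, the determinant comes from a representation $\rho_\epsilon$ of $\Phi$ over $\O[1/p][\epsilon]/\epsilon^2$. The traces converge uniformly, and the trace form of $\rho_\epsilon$ is non-degenerate. So the relations \eqref{eq:relations} and the tame relation pass to the limit.

Write $\rho_\epsilon(\sigma_\psi) = 1+\epsilon X$. Since $q_v \to 1$, the matrix $X$ commutes with $\rho'(g_\psi)$. Modulo $\epsilon$, the image of $U_\psi$ is a simple eigenvalue of $\rho'(g_\psi)$. By \eqref{eq:relations}, $X$ is a multiple of the corresponding projector. But $\tr X=0$ as we killed $\mathfrak a$, so $X=0$. Modulo any power of $\varpi$, the specializations of $\Tr_j$ therefore eventually factor through $\Gamma_0$. They converge on words in the $\gamma_i$, so they converge uniformly on $\Gamma_F$. Hence $\rho_\epsilon$ is pulled back from a conjugate self-dual deformation of $\rho'$ that is unramified outside $S$.

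This deformation is semistable above $p$. To see this, increase $h$ to cover the weights of $\pi$. Let $\mathcal K \subset \O[[\Gamma_F]]$ be the intersection of the open left ideals whose quotient is $h$-semistable at the chosen places above $p$. It is the annihilator of all $h$-semistable modules, and the quotient by $\mathcal K$ is $h$-semistable. Each $\Tr_j$ vanishes on $\mathcal K$, so $\rho_\epsilon(\mathcal K)=0$. Now apply Fact~\ref{fact:bounded}(2).

The local Weil-Deligne representations of $\rho'$ are generic, so the class of $\rho_\epsilon$ lies in $H^1_f(F^+,\ad \rho')$; see \cite[\S1]{allen}. This group vanishes whenever $\rho'$ is automorphic and irreducible over $F_\infty$ \cite[Theorem A]{thorne}. So the deformation is trivial. The image of $U_\psi$ is then a simple root of a polynomial over $\O$, and lies in $\O$. This contradicts the surjectivity of $R \to \O[\epsilon]/\epsilon^2$.
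\end{proof}

\subsection{Transporting an Eigenvector}

\begin{proof}[Proof of Proposition~\ref{prop:congruence}]
Let $\mathcal I$ be the kernel of the multiplication map $R_j \widehat{\otimes}_{\O[\Theta_j]} D_j \to D_j$. Its Fitting ideal annihilates it, and maps under $x'$ onto the Fitting ideal of $\Psi_j$. By Lemma~\ref{lem:cotangent} there are a constant $\kappa$ and elements $e_j$ with $e_j\mathcal I=0$ and $x'(e_j) = \varpi^\kappa$.

Lift $m_0$ to $m \in M_j$, and put $w_j = e_j(m \otimes 1)$, an element of the free $D_j$-module $M_j \otimes_{\O[\Theta_j]} D_j$. Then $R_j$ acts on $w_j$ through $R_j \to D_j$, and $x'(w_j) = \varpi^\kappa m_0$. Let $\mathfrak c_j \subset D$ be the preimage of the ideal generated by the coordinates of $w_j$. We have $x'(\mathfrak c_j) = \varpi^\kappa \O$.

Suppose that $\tr \rho(g_0) \notin k$ for some $g_0$. Choose a monic $H \in \O[X]$ vanishing at the trace of $g_0$ for each of the finitely many automorphic representations of level $U$. Write $P_{\phi_v}(X) = (X-U_v)P^\flat_v(X)$, and put
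\[
f_j = H(\Tr_j(g_0)) \prod_{v \in Q_j} P^\flat_v(q_vU_v) \, P^\flat_v(q_v^{-1}U_v) \in R_j.
\]
The first factor kills the forms that are unramified at all $v \in Q_j$. The factor at $v$ kills those with a Steinberg block at $v$. So $f_jM_j \subset \mathfrak a M_j$. Put $\mathfrak p = \ker(x : D \to \Lambda)$, and note that $x$ kills $\mathfrak a$. Applying $f_j$ to $w_j$, we find that
\[
\widetilde{f}_j \mathfrak c_j \subset \mathfrak p \mathfrak c_j + t^jI,
\]
where $\widetilde{f}_j \in D$ lifts the image of $f_j$ in $D_j$. Moreover $x(\widetilde{f}_j)$ divides a fixed power of $t$. This is because $\tr \rho(g_0)$ is transcendental over $k$, and $x$ sends each of the other factors to $P'_{\rho(\phi_v)}(x(u_v))$, which divides $t^a$.

The rings $D/\m_D^i$ are finite. So along a subsequence, $\widetilde{f}_j$ and $\mathfrak c_j$ are eventually constant modulo each $\m_D^i$. Their limits satisfy $f\mathfrak c \subset \mathfrak p\mathfrak c$, $f \notin \mathfrak p$, and $x'(\mathfrak c) \neq 0$. By Nakayama's lemma $\mathfrak c D_{\mathfrak p}=0$. This is impossible for a non-zero ideal of the domain $D$.
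\end{proof}

\section{Constructing the Congruence} \label{sec:dwork}

We now prove Theorem~\ref{thm:rigid}. By inducing, we may assume that $x$ is a representation of $\Gamma_\QQ$. Suppose first that the identity component of its Zariski closure is solvable. On an open subgroup, the semisimplification of $x$ is then a sum of bounded characters. These have finite order by Fact~\ref{fact:bounded}(1) and class field theory, so the identity component is unipotent. We assume from now on that it is not solvable, and derive a contradiction.

\subsection{An Ample Polarized Representation}

Let $H_1 \neq 1$ be the adjoint group of the semisimple quotient of the identity component. Let $V$ be the simple $H_1$-module whose highest weight is the sum of the positive roots. Extend $V$ to $\on{Aut}(H_1)$ by letting the pinned automorphisms fix a highest weight vector $v$. It has an $H_1$-invariant bilinear form, unique up to scaling, and $(v,n_0v) \neq 0$ for the Tits lift $n_0$ of the longest Weyl element. Since $n_0$ is fixed by the pinned automorphisms and $n_0^2=1$, the form is symmetric and invariant under $\on{Aut}(H_1)$.

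After extending $\KK$, the conjugation action on $H_1$ gives an orthogonal representation $r_0$ of $\Gamma_\QQ$ on $V$. It is bounded, being a subquotient of a tensor construction in $x$. Take a stable lattice $X$ that is maximal subject to $X \subset X^\vee$. Then $tX^\vee \subset X$, and $X+t^{1/2}X^\vee$ is self-dual. So we may assume that $r_0$ preserves a perfect symmetric form over $\Lambda$. Put $N = 2\dim V \geq 6$ and $n=N^2$.

Apply Proposition~\ref{prop:local} to $r_0 \oplus r_0$. It gives a field $L$, which we take Galois over $\QQ_p$, and crystalline characters $\delta_1,\ldots,\delta_N$. Choose a totally real field $F^+$ whose completions above $p$ are all isomorphic to $L$. Choose a CM quadratic extension $F/F^+$, split above $p$ and not contained in $F^+(\zeta_{p^\infty})$. Let $F_0$ be the extension of $F_\infty$ cut out by $r_0$.

Next choose a CM quadratic extension $F_1/F^+$ and a totally real extension $F_2^+/F^+$ of degree $N$. We require that both split completely above $p$, and that $\Gamma_{F_0}$ act on their embeddings through all of $S_2 \times S_N$. This is possible by weak approximation, since we may make inertia a transposition in either factor at places unramified in $F_0$. Put $F_2 = FF_2^+$, and fix a prime $\ell > 2N+3$ different from $p$. Choose two places $v_1,v_2$ of $F^+$ that are unramified in $F_0$ and split completely in $F_1F_2$. By \cite[Lemma A.2.5]{blggt} there are de Rham characters $\theta_i$ of $\Gamma_{F_i}$ such that:
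\begin{itemize}
\item $\theta_1\theta_1^c = \chi^{1-N}$ and $\theta_2\theta_2^c = \chi^{N-n}$;
\item for one place of $F$ above each $v \mid p$, the restrictions of $\theta_2$ to inertia at the $N$ places above it are those of $\delta_1,\ldots,\delta_N$;
\item above $v_1$ and $v_2$, the character $\theta_i$ ramifies only at one conjugate pair of places above $v_i$, where inertia has image $\mu_\ell$.
\end{itemize}
Let $s_1 = \on{Ind}_{F_1}^{F^+}\theta_1$ and $s_2 = \on{Ind}_{F_2}^{F}\theta_2$. Then $r = r_0 \otimes \overline{s}_1$ maps $\Gamma_{F^+}$ to $\GSp_N(\Lambda)$, with multiplier $\chi^{1-N}$. Define
\[
\rho = r|_{\Gamma_F} \otimes \overline{s}_2 : \Gamma_F \to \GL_n(\Lambda).
\]
This is polarized. Indeed, the pairing $\langle y,r(c)z\rangle$ on $r$ is symmetric, and so is the natural conjugate pairing on $s_2$.

\begin{lem} \label{lem:ample}
The representation $\rho$ is ample.
\end{lem}

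\begin{proof}
By Fact~\ref{fact:bounded}(1), $\ker \rho$ has open image in $\Gal(F_\infty/F)$. So $\Delta$ is open in $\rho(\Gamma_F)$, and is topologically finitely generated. The identity component of its Zariski closure $H$ is the image of $H_1$. Put $\omega = \overline{s}_1 \otimes \overline{s}_2$ and $\Omega = \omega(\Gamma_{F_0})$, so that $1 \otimes \Omega$ is a normal subgroup of $\Delta$. The group $\Omega$ is monomial, with permutation group $S_2 \times S_N$. It contains the group $Z$ of matrices $\on{diag}(\zeta,\zeta^{-1}) \otimes \on{diag}(\zeta_1,\ldots,\zeta_N)$ with all entries in $\mu_\ell$.

We first show that the simple projectors of $\Omega$ span $\End(\omega)$. Each matrix position is occupied by some $g \in \Omega$ whose image in $S_N$ is trivial, or is a $3$-cycle or $5$-cycle of order prime to $p$. Let $C$ be the cycle of $g$ through that position. The cycles of $g$ are products of cycles in the two factors. Hence, for $z \in Z$, a coincidence between an eigenvalue of $zg$ on $C$ and one on another cycle prescribes the value of a non-trivial character of $Z$. So for all but a fraction $2N/\ell$ of the $z$, the block $(zg)|_C$ is a combination of simple projectors. A non-zero linear form in the diagonal entries of $z$ vanishes on at most a fraction $3/\ell$ of $Z$. The remaining $z$ therefore span the diagonal matrices, which gives the desired matrix unit.

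The projectors onto the highest weight lines of $V$ span $\End(V)$, because $V$ is simple and opposite pairs of Borel subgroups are dense among all pairs. The tensor product of such a projector with a simple projector of $\Omega$ is a simple projector of an element of $H$. Now the variety of elements together with a simple eigenvalue is \'etale over $H$, so its points above $\Delta$ are dense. This proves Definition~\ref{def:ample}(i).

Let $\psi$ be as in (ii), and let $\widetilde{H} \subset M_n \rtimes H$ be the Zariski closure of its graph. By the same density argument, $\tr(Xe)=0$ for all $(X,h) \in \widetilde{H}$ and all simple projectors $e$ of $h$. By (i), $\widetilde{H} \to H$ is bijective on points, so $\widetilde{H}^\circ$ is reductive. A simple module for a connected reductive group has no self-extensions \cite[II.2.12]{jantzen}. After subtracting a coboundary, $\psi$ is thus a cocycle of $H/H^\circ$ with values in $\End(\omega)$.

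The diagonal subgroup of $\Omega$ has order prime to $p$, and its invariants in $\End(\omega)$ are the diagonal matrices. By Shapiro's lemma $H^1(\Omega,\End(\omega)) = \on{Hom}(S_{N-1},k)=0$. So we may assume that $\psi$ is a homomorphism from $H/H^\circ\Omega$ to the scalars. It vanishes on every element with a simple eigenvalue, and each coset contains such an element. Namely, use $\Omega$ to make the second factor diagonal with a simple entry. Then use $H^\circ$ to make the first factor a pinned automorphism times a generic value of the sum of the positive coroots. Hence $\psi=0$.
\end{proof}

Extend $\Lambda$ and fix $a$ as in Lemma~\ref{lem:constant}.

\subsection{The Dwork Family}

We use three known results.

\begin{fact}[{\cite[\S\S4--5]{blght}}] \label{fact:dwork}
Let $d$ be a sufficiently large odd integer, and put $E_d = \QQ(\zeta_d)^+$. On $\mathcal T = \mathbf P^1 - (\mu_d \cup \{\infty\})$ over $E_d$ there is a compatible system of rank $N$ lisse sheaves $V_\lambda$, indexed by the finite places of $E_d$ and cut out of the cohomology of the Dwork family. Its fibers are pure, have Hodge-Tate weights $0,\ldots,N-1$, and are symplectic with multiplier $\chi^{1-N}$. Geometrically, $V_\lambda$ is pulled back along $z \mapsto z^d$ from the symplectic hypergeometric local system whose monodromy is generated by the companion matrices of
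\[
(X-1)^N \quad \text{and} \quad \prod_{i \text{ odd},\ |i|<N} (X-\eta^i),
\]
where $\eta$ is a primitive $d$th root of unity. If $\lambda \nmid 2d$, the geometric monodromy modulo $\lambda$ is $\Sp_N(k_\lambda)$.
\end{fact}

In \cite{blght} the integer $2d$ is inverted in the coefficients. The defining projector is a combination of automorphisms of the family, so with rational coefficients it defines $V_\lambda$ for every $\lambda$.

\begin{fact}[{\cite[Theorem 2.1]{pt}}] \label{fact:pt}
A pure, regular, totally odd polarized weakly compatible system over a CM field becomes a sum of cuspidal automorphic systems over a finite CM extension. The extension may be chosen linearly disjoint from any given finite extension.
\end{fact}

\begin{fact} \label{fact:eigenvariety}
Let $r'$ be an absolutely irreducible automorphic representation of $\Gamma_F$. After a solvable CM extension, linearly disjoint from any given finite extension, $r'$ is a uniform $p$-adic limit of automorphic representations whose Hodge-Tate weights at each embedding are arbitrarily far apart.
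\end{fact}

Indeed, after such an extension $r'$ has Iwahori level above $p$ and defines a point on the eigenvariety of a definite unitary group. Classical points of very regular weight accumulate there; see \cite{chenevier2} and \cite[\S2]{nt2}. Near an absolutely irreducible point, the pseudocharacter on the eigenvariety comes from a family of irreducible representations.

\begin{prop} \label{prop:dwork}
After an admissible extension of $F$ and an extension of $\O$, there are $\tau \in \varpi\O$ and an automorphic $r_1 : \Gamma_F \to \GL_N(\O)$ such that:
\begin{enumerate}
\item $p \equiv 0$, $s_2 \equiv \overline{s}_2$ and $r_1 \equiv r$ modulo $\tau^{10a}$, where $t \mapsto \tau$;
\item at each embedding, the Hodge-Tate weights of $r_1$ differ by at least $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a large multiple of $[k:\FF_p]$. By Zsigmondy's theorem there is a prime $d_0$ modulo which $p$ has order $2f$. As $d_0>2f$, we may assume that $F$ and $\rho$ are unramified at $d_0$. Put $d = d_0p^j$. Let $\lambda \mid p$ be a place of $E_d$, with uniformizer $\tau$; its residue field $k_\lambda = \FF_{p^f}$ contains $k$. For large $j$ the first two congruences in (1) hold. The extension $FE_d/F$ is admissible, by ramification at $d_0$ and because $F \not\subset F^+(\zeta_{p^\infty})$.

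We claim that the geometric monodromy of $V_\lambda$ is $\Sp_N(\O_\lambda)$. The companion matrices for $d$ and for $d_0$ have the same reduction, so by Fact~\ref{fact:dwork} they generate $\Sp_N(k_\lambda)$ modulo $\lambda$. In particular the stable lattice is unique up to scaling. It is therefore self-dual after scaling the form, and stable under the arithmetic monodromy. The second companion matrix is diagonalizable over $\ZZ_p[\zeta_d]$, which is unramified over $\O_\lambda$. Its $d_0$th power has a primitive $p^j$th root of unity as an eigenvalue, so is trivial modulo $\lambda$ but not modulo $\lambda^2$. Now $\mathfrak{sp}_N(k_\lambda)$ is a simple $\FF_p[\Sp_N(k_\lambda)]$-module and a perfect Lie algebra. So the two matrices generate $\Sp_N(\O_\lambda/\lambda^2)$, and by taking commutators they generate $\Sp_N(\O_\lambda)$ topologically. This group is perfect, so passing to the cyclic cover does not change it.

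Over $F^+E_d$, consider the finite \'etale cover of $\mathcal T$ classifying symplectic isomorphisms between this lattice and $r$, modulo $\tau^{10a}$. It is geometrically connected by the claim. It has points at every real place, because any two involutions with multiplier $-1$ are conjugate. By the theorem of Moret-Bailly \cite[Proposition 3.1.1]{blggt}, it has a point over a totally real field giving an admissible extension.

The fiber of $V_\lambda$ at this point is congruent to $r$. It is absolutely irreducible over every admissible extension, because its tensor product with $s_2$ is congruent to $\rho$ and Lemma~\ref{lem:constant}(1) applies. By Fact~\ref{fact:pt} it becomes automorphic over an admissible extension. Finally, use Fact~\ref{fact:eigenvariety} to arrange (2) without disturbing (1).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}

Put $\rho' = r_1 \otimes s_2$, so that $\rho' \equiv \rho \bmod \tau^{10a}$. The weights of $s_2$ at each embedding are $N$ consecutive integers. Thus $\rho'$ belongs to a pure, regular, totally odd polarized compatible system. It is irreducible over every admissible extension, so by Fact~\ref{fact:pt} we may assume that it is automorphic.

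We check that $\rho$ and $\rho'$ are linked. Let $w$ be a finite place, lying over one of our chosen places if $w \mid p$. Pass to an extension of $F_w$ over which $r$ and $s_2$ are residually trivial. After a further extension, $r$ and $s_2$ lie in a common irreducible $\O$-flat family $\mathbf s$, for the following reasons.
\begin{itemize}
\item If $w \mid p$, then $r$ becomes $r_0 \oplus r_0$, and $s_2$ becomes a sum of unramified twists of the $\delta_i$. Both lie on the crystalline component given by Proposition~\ref{prop:local}.
\item If $w \nmid p$, inertia acts quasi-unipotently on $r$, hence through a finite group since $\Lambda$ has characteristic $p$. It also acts on $s_2$ through a finite group. So both become unramified, and we use the universal unramified lift.
\end{itemize}
The irreducible family $r_1 \otimes \mathbf s$ specializes to $\rho'$, and in characteristic $p$ to $1 \otimes r$. The latter is conjugate to $\rho = r \otimes 1$ by exchanging the factors. The family lies in an irreducible component of the $\O$-flat lifting ring of the trivial representation, or of a semistable lifting ring if $w \mid p$. This component is stable under conjugation, so it links $\rho$ and $\rho'$.

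By Proposition~\ref{prop:congruence}, $\tr \rho$ takes values in the finite field $k$. As $\rho$ is absolutely irreducible, its image is finite. This contradicts $H_1 \neq 1$, and completes the proofs of Theorem~\ref{thm:rigid} and Theorem~\ref{thm:main}. \qed

\end{document}
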